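# ON THE MEAN SQUARE OF THE 2-TORSION IN CLASS GROUPS OF CUBIC FIELDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We count pairs of pencils of ternary quadratic forms with the same determinant. We prove that the mean square of the order of the 2-torsion subgroup of the class group is $15/8$ for totally real cubic fields and $3$ for complex cubic fields. It follows that a positive proportion of cubic fields have even class number.

## Introduction

Let $K$ be a cubic field with discriminant $\Delta_K$, class group $\mathrm{Cl}_K$ and unit rank $u$. We fix $u$ and order the fields by $|\Delta_K|$. The Cohen–Lenstra–Martinet heuristics, as corrected by Malle [11], predict that $|\mathrm{Cl}_K[2]|$ has mean $1+2^{-u}$ and mean square $(1+2^{-u})(1+2^{1-u})$. Bhargava [3] proved the first prediction, which implies that a positive proportion of cubic fields have odd class number. To our knowledge, it was not known that the mean square is finite, or that a positive proportion have even class number. Combining [3] with [7] bounds the sum of the squares over $|\Delta_K|\le X$ by $O(X^{1.2785})$. For monogenized cubic fields, a thin family with different moments, Bhargava, Shankar and Swaminathan [6] proved upper bounds for the mean square. See also [4].

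We prove the second prediction in Theorem (5.1). By Corollary (5.4), at least $5/24$ of the totally real and $1/3$ of the complex cubic fields have even class number.

In §1, we attach lattices to elements of order two. As in [7], short vectors give small elements of square norm. We show that a short vector for each of two elements leaves a linear problem of rank four, whose shape is governed by the product of the two elements. After some counting lemmas in §2, this gives an upper bound of the right order in §3.

In §4, we fix one element and average over the other, a strategy used in [5], [6]. In our case the average is an integral over an orthogonal group defined over an imaginary quadratic field, and we evaluate it by a theorem of Mozes and Shah [12]. In §5, we finish the proof.

The lattice of integral binary forms of degree $n$ in $x,y$ is denoted by $S_n$, and $S_n(A)=S_n\otimes A$. We write $f(\theta)$ for $f(\theta,1)$, and $[a,b]$ for the determinant of two linear forms. The adjugate of a matrix $M$ is $M^*$. The largest integer whose square divides $n$ is $\mathrm{sq}(n)$. The letters $C$ and $\epsilon$ denote a large and an arbitrarily small positive constant, which may change from line to line. We put $R=X^{1/12}$.

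### §1 Pencils of ternary quadratic forms

A *pencil* of size $n$ is a symmetric $n\times n$ matrix of linear forms in $x,y$. For pencils $M,Q$ of sizes $3,2$, put $g_M=-\det M$, $h_Q=-\det Q$ and $\langle v,v'\rangle_Q={}^tvQ^*v'$. Then

$$(1.1)\qquad M=\begin{pmatrix}Q&w\\{}^tw&d\end{pmatrix}\quad\text{implies}\quad g_M=d\,h_Q+\langle w,w\rangle_Q .$$

If $Q$ has entries $a,b,c$, the discriminant of $h_Q=b^2-ac$ is $D(Q)=[a,c]^2-4[a,b][b,c]$. Let $\iota(Q)$ be the index of $\mathbb Za+\mathbb Zb+\mathbb Zc$ in $S_1$.

Let $k$ be $\mathbb Q$ or a completion of it. Let $g$ be a separable cubic form with $g(1,0)\ne0$, and $K=k[\theta]$ the algebra defined by $g(\theta)=0$. If $g_M=g$, then $-M^*(\theta)=\delta\,\zeta\,{}^t\zeta$, where the entries of $\zeta$ form a basis of $K$. We call $\delta\in K^\times/K^{\times2}$ the *class* of $M$. An integral $g$ is *maximal* if its cubic ring is the maximal order. Then $\mathfrak I=(1,\theta)$ satisfies $\mathfrak I^n=\{f(\theta)\mid f\in S_n\}$ for $n\geq2$. We use the following case of the parametrization in [1], [16].

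**Proposition (1.2)** (1) *The class is a bijection from the $\mathrm{SL}(3,k)$-orbits with $g_M=g$ to the elements of $K^\times/K^{\times2}$ of square norm. The stabilizer is the group of square roots of $1$ in $K$ of norm $1$.*

(2) *Let $g$ be maximal over $\mathbb Z$ or $\mathbb Z_p$. An orbit has integral points if and only if $\delta$ has even order at every prime. These points form one integral orbit, with the same stabilizer, and have rank at least two at every closed point of $\mathbb P^1$. For them, the entries of $\zeta$ form a basis of the ideal $\mathcal L_\delta$ defined by $\delta\mathcal L_\delta^2=\mathfrak I^2$.*

So we identify $\mathcal L_\delta$ with the dual of the lattice $\mathbb Z^3$ carrying $M$. For $\alpha\in\mathcal L_\delta$, define $h_\alpha\in S_2$ by $h_\alpha(\theta)=\delta\alpha^2$. If $\alpha$ is primitive, then $h_\alpha=h_Q$, where $Q$ is the restriction of $M$ to the plane $\alpha^\perp$, and the content of $h_\alpha$ is squarefree.

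For a cubic field $K$, let $U_K$ be the group of classes $\delta$ such that $K(\sqrt\delta)/K$ is unramified at all places. Then $|U_K|=|\mathrm{Cl}_K[2]|$, and (1.2)(2) applies to every $\delta\in U_K$. If $\delta\neq1$, then $a\ne0$ and $D(Q)\neq0$, since otherwise $h_\alpha(\theta)$ would be a square.

A real pencil of trivial class, with $g_M$ of discriminant $\asymp X$ and given sign, is obtained from a fixed pencil by $\mathrm{SL}(2,\mathbb R)\times\mathrm{SL}(3,\mathbb R)$ and a scalar $\asymp R$. Transporting the standard norms, we get Euclidean norms of covolume one on $S_n$, on $\mathbb Z^3$ and on its dual. They satisfy

$$(1.3)\qquad |{}^teMe'|\ll R|e||e'|,\qquad |h_\alpha|\asymp R^2|\alpha|^2 .$$

We say that $g$ has *level* $t$, a power of two with $t\ge1$, if $|\sum a_ix^iy^{n-i}|\asymp\max|a_i|t^{2i-n}$. Every $K$ has a maximal form of some level $t=t(K)$. The substitutions $x\mapsto x+my$ give $\gg t^2$ such forms. Since $g(1,0)\ne0$, we have $t\ll R$.

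Let $\lambda_i=\lambda_i(\delta)$ be the successive minima of $\mathcal L_\delta$, and $\kappa(\delta)=\lambda_3/\lambda_1$. Since $\lambda_1\lambda_2\lambda_3\asymp1$,

$$(1.4)\qquad \kappa^{-2/3}\ll\lambda_1\ll\kappa^{-1/3}\ll\lambda_2,\qquad \lambda_3\ll\kappa^{2/3}.$$

Let $\rho$ and $s\geq1$ be powers of two, and put $u_1=(\rho/s)^{1/2}$, $u_2=(\rho s)^{1/2}$. A basis $e_1,e_2$ of $\alpha^\perp$ has *type* $(\rho,s)$ if $|\alpha|\asymp\rho$ and $|e_j|\asymp u_j$. For $\delta\ne1$, the corresponding $Q$ lies in

$$\mathcal B(\rho,s)=\{Q\mid 0<|a|\ll R\rho/s,\ |b|\ll R\rho,\ |c|\ll R\rho s,\ D(Q)\neq0\}.$$

A reduced basis has some type. Replacing $e_2$ by $e_2+me_1$, it gives $\gg s$ different $Q$ of that type.

Put $\Lambda_Q=S_1^2/Q\mathbb Z^2$. This group has rank two and may have torsion. We give $\Lambda_Q\otimes\mathbb R$ the quotient of the Lebesgue measures, so that $\Lambda_Q$ has one element per unit volume, counting torsion.

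Now let $\delta_1,\delta_2\in U_K$ and $\delta_3=\delta_1\delta_2$. For $i=1,2$, take a primitive $\alpha_i\in\mathcal L_{\delta_i}$ and a basis of $\alpha_i^\perp$ of type $(\rho_i,s_i)$. Write the pencils as in (1.1), with blocks $Q_i,w_i$, and put $h_i=h_{Q_i}$. On $\Lambda=\Lambda_{Q_1}\oplus\Lambda_{Q_2}$ we have the pairing

$$\langle(v_1,v_2),(v_1',v_2')\rangle=\langle v_1,v_1'\rangle_{Q_1}-\langle v_2,v_2'\rangle_{Q_2}\in S_3/(h_1S_1+h_2S_1).$$

**Proposition (1.5)** *Suppose $\mathrm{Res}(h_1,h_2)\neq0$. There is a norm on $\Lambda\otimes\mathbb R$, depending only on $R,t,Q_1,Q_2$ and the types, with the following properties.*

(1) *Its unit ball has volume $\ll R^8\rho_1\rho_2$.*

(2) *The element $z_0=(w_1,w_2)$ determines $g$, and $\|z_0\|\ll1$.*

(3) *There are $z_1,z_2,z_3\in\Lambda$ with $\|z_i\|\ll1+\rho_1\rho_2\lambda_i(\delta_3)$, such that $z_0,\dots,z_3$ are independent and all $\langle z_i,z_j\rangle$ vanish.*

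*Proof.* For a type $(\rho,s)$, give $S_1(\mathbb R)^2$ the norm whose unit ball bounds the $j$-th entry by $Ru_j/\rho$. This ball has volume $\asymp R^4\rho^{-2}$. We have $\|Q\xi\|\ll1$ if $|\xi_j|\le1/(\rho u_j)$, and these $\xi$ have volume $\asymp\rho^{-3}$. So the quotient ball has volume $\ll R^4\rho$. Taking the maximum of the two quotient norms gives (1).

The third basis vector has length $1/|\alpha_i|$ modulo the plane. So $\|z_0\|\ll1$ by (1.3). By (1.1), $z_0$ determines $g$ modulo $h_1$ and $h_2$, which gives (2).

Define $\pi:\Lambda\otimes\mathbb R\to S_3(\mathbb R)$ by $\pi(v_1,v_2)\equiv\langle v_i,w_i\rangle_{Q_i}\bmod h_i$ for $i=1,2$. Then $\pi(z_0)=g$. Let $\beta\in\mathcal L_{\delta_3}$. Since $\delta_2\mathcal L_{\delta_2}\mathcal L_{\delta_3}=\mathfrak I\mathcal L_{\delta_1}$, there is $\ell=(v_1,d_1)\in S_1^3$ with ${}^t\ell(\theta)\zeta_1=\delta_2\alpha_2\beta$. Then $f_1=\langle v_1,w_1\rangle_{Q_1}+d_1h_1$ satisfies

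$$f_1(\theta)=\delta_1\delta_2\alpha_1\alpha_2\beta .$$

We obtain $v_2,f_2$ symmetrically. Then $f_1-f_2=mg$ with $m\in\mathbb Z$, and $z=(v_1,v_2+mw_2)$ has $\pi(z)=f_1$. Vectors $\beta$ realizing the three minima give $z_1,z_2,z_3$. The four forms $\pi(z_i)$ are independent, so $\pi$ is an isomorphism.

For two of these forms $f,f'$, we have $ff'(\theta)\in h_1h_2(\theta)\mathfrak I^2$. So $ff'\equiv gf''\bmod h_1h_2$ in $\mathbb Z[x,y]$ for some $f''\in S_3$. On the other hand,

$$\langle v,w\rangle_Q\langle v',w\rangle_Q\equiv\langle v,v'\rangle_Q\langle w,w\rangle_Q\bmod h_Q .$$

Since $g$ is a prime element not dividing $h_i$, we get $\langle v_i,v_i'\rangle_{Q_i}\equiv f''\bmod h_i$ for both $i$. So the pairings vanish.

Finally, repeat the construction over $\mathbb R$. We can choose $|\ell|\ll R\rho_2|\beta|$, and similarly on the other side. Then $\|v_i\|$, $R^{-3}|f_i|$ and $|m|$ are all $\ll\rho_1\rho_2|\beta|$. The resulting vector differs from $z$ by a real multiple of $z_0$. Subtracting an integral multiple of $z_0$ from $z$ proves (3).

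Q.E.D.

### §2 Counting lemmas

The first lemma is essentially due to Venkov (see [9]).

**Lemma (2.1)** *Consider a ternary quadratic space over a $p$-adic field with odd residue cardinality $q$, whose determinant has even order. Let $v_1,v_2$ have an integral Gram matrix with determinant of order $n$, and let $\varphi$ be the least order of an entry. The number of maximal integral lattices containing $v_1,v_2$ is $\ll(n+1)q^{\lfloor\varphi/2\rfloor}$. It is at most $n+1$ if $n\le1$.*

*Proof.* An anisotropic space has only one maximal lattice. Otherwise the maximal lattices are unimodular. Identify the space with the $2\times2$ matrices of trace zero. The lattices then correspond to the vertices $\mathbf x$ of the tree of $\mathrm{PGL}(2)$, and $\mathbf x$ contains $v$ if and only if $\mathrm{dist}(\mathbf x,v\mathbf x)\le\mathrm{ord}\det v$.

We may take $v_1,v_2$ orthogonal, with norms of orders $\varphi,n-\varphi$. The involution $v_1$ fixes either a point or a line, and in the second case $v_2$ reflects that line. So $\mathbf x$ is within $\varphi/2$ of a segment of length at most $n-\varphi$. If $\varphi$ is odd, the segment is the midpoint of an edge. Both bounds follow.

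Q.E.D.

The next lemma follows the method of Erdős [10] and Shiu [14].

**Lemma (2.2)** *Let $\mathcal B\subset\mathbb Z^6$ be a box with sides between $R^{1/2}$ and $R^2$, and $G$ an integral polynomial with $|G|\le R^C$ on $\mathcal B$. For $p$ in a set $\mathcal P$ of primes, assume the following.*

(1) *In $\mathbb Z_p^6$, the set $\{p\mid G\}$ has measure $\pi_p\le\min(1/2,C/p)$. For $n\ge2$, the set $\{p^n\mid G\}$ has measure at most $Cp^{-\max(2,n/C)}$.*

(2) *$W_p\geq0$ is a function which, where $\mathrm{ord}_pG=n$, depends only on the class modulo $p^{n+1}$ and is at most $(n+1)^C$. It equals $1$ where $n=0$.*

*Then, with products over $\mathcal P$,*

$$\sum_{\mathcal B,\ G\neq0}\ \prod_pW_p\ll|\mathcal B|\prod_{p\le R}\max\Bigl(1,\int W_p\Bigr).$$

*Proof.* Put $Z=R^{1/100}$ and $y_i=Z^{1/i}$. Let $d_i$ be the part of $G$ composed of primes $p\le y_i$ in $\mathcal P$. We sort the points by the least $i$ with $d_i\le Z$, so that $i\ll\log R$. The primes above $y_i$ contribute $\ll\min(C^i,R^\epsilon)$. If $i\geq2$, some $e\mid d_{i-1}/d_i$ satisfies $Z<d_ie\le Z^2$. If $i=1$, put $e=1$.

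Fix $d=d_i$, $e$, and a class modulo $(de)^2$. The upper bound sieve bounds the number of points by a constant times

$$|\mathcal B|(de)^{-12}\prod_{p\le y_i,\ p\nmid d}(1-\pi_p).$$

Summing settles $i=1$. For $i\geq2$, insert the factor $(de/Z)^\sigma\geq1$, where $\sigma=\min(\sigma_0,A/\log y_{i-1})$ with $\sigma_0$ small and $A$ large. The sum of $\prod_{p\le y_i}W_p$ over our points is then

$$\ll|\mathcal B|Z^{-\sigma}\prod_{p\le y_i}\int W_p\,p^{\sigma\,\mathrm{ord}_pG}\prod_{y_i<p\le y_{i-1}}\bigl(1+O_A(1/p)\bigr).$$

By (1), each integral is $\int W_p+O_A(\sigma p^{-1}\log p+p^{-3/2})$. So this is $O_A(Z^{-\sigma})$ times the asserted bound. Since $Z^{-\sigma}=\max(Z^{-\sigma_0},\exp(-A(i-1)))$, the sum over $i$ is bounded.

Q.E.D.

Put

$$\mathcal E(\rho,s)=\Bigl(1+\frac{ts}{R\rho}\Bigr)\Bigl(1+\frac t{R\rho}\Bigr)\Bigl(1+\frac t{R\rho s}\Bigr).$$

If there is a nonzero linear form of norm at most $Y$, there are $\ll Y^2+Yt$ such forms. Hence $|\mathcal B(\rho,s)|\ll(R\rho)^6\mathcal E(\rho,s)$.

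**Lemma (2.3)** (1) *For $\rho,s\le X^C$, the sum of $\mathrm{sq}(\iota(Q))$ over $\mathcal B(\rho,s)$ is $\ll X^\epsilon(R\rho)^6\mathcal E(\rho,s)$.*

(2) *The sum of $\iota(Q)$ over all $Q$ with $D(Q)\ne0$ and coefficients at most $Y$ is $\ll Y^{6+\epsilon}$.*

(3) *Among these $Q$, the number with $p^2\mid D(Q)$ for some $p>P$ is $\ll Y^6/P+o(Y^6)$.*

*Proof.* Write $a=m\ell$ with $\ell$ primitive. Then $\iota(Q)$ divides $m[\ell,b]$ and $m[\ell,c]$, which are not both zero. For $Y\geq|\ell|$, the forms $c$ with $|c|\le Y$ have $|[\ell,c]|\ll|\ell|Y$, and each value occurs $\ll Y/|\ell|$ times. The same holds for $b$. Now (1) follows from

$$\sum_{m\le Y_1,\ n\le Y_2}\mathrm{sq}(mn)\ll(Y_1Y_2)^{1+\epsilon}.$$

For (2), the sum of $\gcd([\ell,b],[\ell,c])$ over $b,c$ is $\ll Y^{4+\epsilon}$, and the sum of $m$ over $a$ is $\ll Y^{2+\epsilon}$.

In (3), counting residue classes handles $p\le Y^{1/2}$. The larger primes leave $O(Y^{7/2})$ values of $D$. Put $J=([a,b],[a,c],[b,c])$. By (2), we may discard $o(Y^6)$ pencils and assume $J_1J_3\ne0$ and $|J|/\iota(Q)\geq Y^{2-1/20}$. Each value of $D$ comes from $O(Y^{2+\epsilon})$ vectors $J$, by the divisor bound. The two coefficient vectors of $Q$ are independent in a plane lattice determined by $J$, of covolume $|J|/\iota(Q)$. So each $J$ comes from $O(Y^{1/10})$ pencils. The total is $o(Y^6)$.

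Q.E.D.

### §3 The upper bound

By a *triple* we mean three nontrivial elements $\delta_1,\delta_2,\delta_3\in U_K$ with product $1$. Fix a large constant $p_0$. Call $p$ *bad* for $Q$ if $p\le p_0$ or $p^2\mid D(Q)$, and let $j(Q)$ be the number of bad primes.

**Lemma (3.1)** *Let $Q_1$ be as in §1, $j=j(Q_1)$, and let $h_1^0$ be the primitive part of $h_1$. If $r\geq C^j\lambda_3(\delta_2)$, there are $\gg C^{-j}r^3$ primitive $\alpha_2\in\mathcal L_{\delta_2}$ with $|\alpha_2|\asymp r$ such that $N=\mathrm{Res}(h_1,h_2)$ satisfies the following.*

(1) *$|N|\gg|h_1|^2|h_2|^2$.*

(2) *$\mathrm{ord}_pN\ll1$ for $p\le p_0$.*

(3) *No bad $p>p_0$ divides $\mathrm{Res}(h_1^0,h_2)\,\mathrm{disc}(h_2)$.*

*Proof.* By compactness, (1) holds on a ball of radius $\gg r$ in the region $|\alpha_2|\asymp r$. The generators of $\mathcal L_{\delta_2}\otimes\mathbb Z_p$ give all $h_2$ in some class modulo $4p$. So (2) holds on a primitive residue class of bounded modulus. For odd $p$, squaring is étale at units. So the expression in (3) is a nonzero polynomial of degree $8$ in $\alpha_2$ modulo $p$.

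Put $z=C_1j$ with $C_1$ large. We can therefore choose a class modulo some $m\le C^j$ which ensures (2), (3) and primitivity at all $p\le z$. In a reduced basis, its intersection with the ball contains a product of progressions of lengths $B_i\asymp r/(m\lambda_i)$.

Each bad $p>z$ removes a proportion $\ll1/z+1/B_3$ of this product. The imprimitive vectors form a proportion

$$\ll\frac1{B_3}+\sum_{z<p\ll mB_3}\Bigl(\frac1p+\frac1{B_3}\Bigr)^2\ll\frac1z+\frac m{B_3}.$$

So at least half of the vectors remain.

Q.E.D.

**Proposition (3.2)** *Let $\rho,s,r_0\le X^C$ with $r_0\gg1$, and fix $Q_1\in\mathcal B(\rho,s)$. Consider the forms $g$ of level $t$ of cubic fields with $|\Delta_K|\asymp X$, together with a triple, such that $Q_1$ comes from a basis of type $(\rho,s)$ for $\delta_1$ and*

$$\lambda_3(\delta_2)\le r_0,\qquad\prod_i\bigl(1+\rho r_0\lambda_i(\delta_3)\bigr)\le\Pi .$$

*Their number is $\ll C^{j(Q_1)}(tr_0)^\epsilon\,\Pi R^6\rho^{-3}$.*

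*Proof.* Take $r\asymp C^jr_0$ and choose $\alpha_2$ by Lemma (3.1). We first fix the resulting $Q_2\in\mathcal B(r,s_2)$ and count the possible $z_0$.

Let $p$ be a prime which is not bad. At a closed point $\mathfrak p$ over $p$ of the scheme $h_1=0$, the completed local ring $O$ is a discrete valuation ring. Let $q$ be its residue cardinality. After trivializing $\mathcal O(1)$, we have $S_1(\mathbb Z_p)=\prod_{\mathfrak p}O$. Over $O$ we have $Q_1^*=\gamma\,\eta\,{}^t\eta$, with $\gamma$ a unit and $\eta$ primitive. So $(v_1,v_2)\mapsto({}^t\eta v_1,v_2)$ maps $S_1(\mathbb Z_p)^4$ onto $\prod_{\mathfrak p}O^3$.

Give $O^3$ the form $(\gamma\oplus-Q_2^*)/h_2$, and put $n=\mathrm{ord}_{\mathfrak p}h_2$. The dual of $O^3$ is integral and contains the columns of $Q_2$, whose Gram matrix is $Q_2$. By (1.5)(3), this dual and the images of the $z_i$ generate an integral lattice. So they lie in a maximal integral lattice $L\subset O^3$. The index of $L$ is $q^n$ if the space is isotropic, and $q^{n+1}$ otherwise. Put

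$$W_{\mathfrak p}=\sum_L\frac{q^n}{[O^3:L]},\qquad W(Q_2)=\prod_{\mathfrak p}W_{\mathfrak p},$$

where $L$ runs over the maximal integral lattices containing the dual.

By Lemma (2.1), $W_{\mathfrak p}\ll(n+1)q^{\lfloor\varphi/2\rfloor}$, where $\varphi=\mathrm{ord}_{\mathfrak p}Q_2$, and $W_{\mathfrak p}=1$ if $n=0$. If $n=1$, the space is isotropic exactly when $\gamma$ times a unit value of $Q_2$ is a square. So $W_{\mathfrak p}\le2$ for half of these $Q_2$, and $W_{\mathfrak p}=1/q$ for the other half.

A bad $p>p_0$ divides $N$ only if it divides the content of $h_1$. There we make the same construction with the indices exchanged, and $n=1$ at each point. At $p\le p_0$ we impose no condition.

We have produced a family of subgroups $\Lambda'\subset\Lambda$, depending only on $Q_1,Q_2$, one of which contains all the $z_i$. It satisfies

$$\sum_{\Lambda'}[\Lambda:\Lambda']^{-1}\ll C^jW(Q_2)/|N|.$$

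By Proposition (1.5) and Minkowski's second theorem, a subgroup which occurs has $\ll C^j\Pi R^8\rho r/[\Lambda:\Lambda']$ elements of norm $O(1)$. Since $|N|\gg R^8(\rho r)^4$, the pair $Q_1,Q_2$ accounts for $\ll C^j\Pi W(Q_2)(\rho r)^{-3}$ triples.

Each triple has $\gg C^{-j}r^3$ choices of $\alpha_2$, and each choice gives $\gg s_2$ pencils $Q_2$. So it suffices to prove

$$(3.3)\qquad\sum_{s_2}\frac1{s_2}\sum_{Q_2\in\mathcal B(r,s_2),\ N\neq0}W(Q_2)\ll(tr)^\epsilon(Rr)^6 .$$

Here $s_2\ll Rrt$ and $\mathcal E(r,s_2)/s_2\ll1/s_2+t/R$. Let $k$ be the norm of $\mathfrak k=\prod\mathfrak p^{\lfloor\varphi/2\rfloor}$. Then $k^2\mid\iota(Q_2)$ and $W\ll X^\epsilon k$. So Lemma (2.3)(1) suffices unless $t,r,s_2\le R^{\epsilon_0}$, where $\epsilon_0$ is a small fixed number. In that range, Lemma (2.3)(2) disposes of $k>R^{1/20}$.

Fix $\mathfrak k$ with $k\le R^{1/20}$. The entries of $Q_2$ lie in a fixed sublattice of $S_1$ of index $k^2$. We apply Lemma (2.2) in a reduced basis of it, with $G=N/k^4$. As local weights we use the above bounds with the factors $q^{\lfloor\varphi/2\rfloor}$ removed. Hypothesis (1) holds because the symmetric $2\times2$ matrices over $O$ with determinant of order at least $n$ have measure $\ll q^{-n}$. The local means are at most $1+O(p^{-2})$ for $p\nmid k$, and the primes dividing $k$ cost $O(k^\epsilon)$. So $\mathfrak k$ contributes $\ll k^{-5+\epsilon}(Rr)^6$ to the inner sum. This proves (3.3).

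Q.E.D.

**Proposition (3.4)** *The number of fields with $|\Delta_K|\asymp X$ and $t(K)=t$, counted with their triples satisfying $\max_i\kappa(\delta_i)\asymp\kappa$, is*

$$\ll X(\kappa t)^\epsilon\min(\kappa^{-1}t,\ \kappa^{2/3}t^{-2})\ll X\kappa^{-1/7}t^{-1/3}.$$

*The same holds with single classes $\delta\ne1$ in place of triples. In particular, $\sum_{|\Delta_K|\le X}|U_K|^2\ll X$.*

*Proof.* Arrange that $\kappa(\delta_1)$ is the largest and that $\lambda_3(\delta_2)\le\lambda_3(\delta_3)\asymp r_0$. Let $\alpha_1$ be a shortest vector. Its type is $(\rho,s)\asymp(\lambda_1,\lambda_3/\lambda_2)$, so $\rho^3/s\asymp\kappa^{-2}$. There are $O(\kappa^\epsilon)$ dyadic choices of $\rho,s,r_0$.

Write $\lambda_i'=\lambda_i(\delta_3)$. By (1.4), the three numbers $\rho r_0\lambda_i'$ are $\ll1$, $\kappa^{1/3}$ and $\kappa$ respectively. The product of the last two is $\ll\kappa^{-2/3}\lambda_3'^2/\lambda_1'\ll\kappa$. So we may take $\Pi\ll\kappa$.

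Since $a\neq0$, we have $R\rho/s\gg1/t$. The coefficient of $x$ in $M$ is nonsingular, so it does not vanish on a plane. This gives $R\rho s\gg t$. Hence $R\rho\gg1$ and $\mathcal E(\rho,s)\ll t^3$. From $t\ll R$ we also get $\mathcal E(\rho,s)\ll s/\rho^2\ll\kappa^{5/3}$.

The sum of $C^{j(Q_1)}$ over $\mathcal B(\rho,s)$ is $\ll(\kappa t)^\epsilon(R\rho)^6\mathcal E(\rho,s)$. This is clear if $\kappa t>R^{\epsilon_0}$, and follows from Lemma (2.2) with $G=D$ otherwise. Sum Proposition (3.2) over $Q_1$ and divide by the multiplicity $st^2$. The result is $\ll X(\kappa t)^\epsilon\kappa^{-1}t^{-2}\mathcal E(\rho,s)$, as required.

For a single class, there are $\gg\rho^{-3}$ choices of a third basis vector of length $\ll1/\rho$. The entries of $w$ are then $\ll Ru_j/\rho$, and $|d|\ll R/\rho^2$. These bounds are $\gg t$, because the first row of the coefficient of $x$ is nonzero. So there are $\ll R^6\rho^{-6}$ choices of $(w,d)$, and each $Q_1$ accounts for $\ll R^6\rho^{-3}$ classes. We conclude as before.

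The last assertion follows by dyadic summation, since there are $O(X)$ cubic fields.

Q.E.D.

### §4 The average for a fixed binary pencil

Let $\phi\geq0$ be a continuous function of a real cubic form $g$ and a real quadratic form $h$. We assume that it has compact support, on which $\mathrm{disc}(g)$ has the given sign, $h$ is positive definite and $\mathrm{Res}(g,h)\neq0$. Put $\phi_R(g,h)=\phi(g/R^3,h/R^2)$.

Fix large numbers $\kappa_0,T,P$. Let $\mathcal Q$ be the set of integral $Q$ with coefficients at most $TR$ such that $h_Q/R^2$ lies in the projection of the support, and

$$\mathrm{ord}_pD(Q)\le P\ \ (p\le P),\qquad \mathrm{ord}_pD(Q)\le1\ \ (p>P).$$

In this section constants may depend on these data, but not on $Q\in\mathcal Q$. The orbits of $\mathrm{GL}(2,\mathbb Z_p)^2$ in $\{D\ne0\}$ are open. So the $Q\in\mathcal Q$ have only finitely many local types at the primes $p\le P$.

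Fix $Q\in\mathcal Q$. Let $\tau$ be the root of $h=h_Q$ in the upper half plane, and $E=\mathbb Q(\tau)$. Then $|\Delta_E|\asymp R^4$. Evaluation at $\tau$ identifies rational pencils with quadratic forms over $E$. For $p>P$, it identifies $S_1(\mathbb Z_p)$ with a fractional ideal of the maximal order $O_p$ of $E_p=E\otimes\mathbb Q_p$.

Write $Q^*(\tau)=\gamma\,\eta\,{}^t\eta$. With $\mu$ a variable in $E$, define varieties over $\mathbb Q$ by

$$\mathcal G=\{(g,\mu)\mid g(\tau)=\gamma\mu^2\},\qquad\mathcal X=\{(M',\mu)\mid(g_{M'},\mu)\in\mathcal G\}.$$

We give them the volume forms $dg/\mathrm N\mu$ and $dM'/\mathrm N\mu$.

A pencil (1.1) with block $Q$ gives the point $(g_M,{}^t\eta\,w(\tau))$ of $\mathcal G$. We call a point *integral* if it comes from an integral pencil. Two pencils give the same point exactly when they differ by adding a combination of $e_1,e_2$ to the third basis vector. So integrality is a local condition. For $p>P$, it just means that $g$ is integral. For $p\le P$, we call an integral point *admissible* if $g$ is maximal at $p$ and the class of $h(\theta)$ is unramified above $p$.

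Let $A(Q)$ be the sum of $\phi_R(g,h)$ over the integral points which are admissible at all $p\le P$. Let $A^*(Q)$ be the corresponding product of local integrals. Then

$$(4.1)\qquad A(Q)=A^*(Q)+o(R^6).$$

Indeed, $\mu$ runs over the image of $S_1^2$, and then $g$ runs over a coset of $hS_1$. Both lattices have mesh $O(1/R)$ relative to the region. The volume form is Lebesgue measure in these coordinates, and the admissible sets have null boundary. So $A(Q)$ is a Riemann sum.

Choose a continuous compactly supported function $\chi\geq0$ on the real pencils of trivial class, whose sum over $\mathrm{SL}(3,\mathbb Z)$ is at most $1$. We require the sum to be $1$ when $g$ is in the projection of the support of $\phi$ and $\kappa\le\kappa_0$. Define functions $\Psi_v$ on $\mathcal X(\mathbb Q_v)$ as follows.

(a) $\Psi_\infty=\phi_R(g_{M'},h)\chi(M'/R)$.

(b) For $p\le P$, $\Psi_p$ is $1$ if $(g_{M'},\mu)$ is admissible and $M'$ is integral of unramified class. Otherwise it is $0$.

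(c) For $p>P$, $\Psi_p$ is the number of $O_p$-lattices containing $O_p^3$ on which $M'(\tau)$ is unimodular, as a form with values in the ideal $S_1(\mathbb Z_p)$.

In case (c), $\Psi_p=1$ if $M'$ is integral and $g_{M'}$ is maximal. This is because $M'(\tau)$ is then the sum of a unimodular binary form and a unary form of even order.

**Lemma (4.2)** *We have $\prod_v\int\Psi_v=2^{-u}(1+\vartheta)A^*(Q)$, where $\vartheta\to0$ as $\kappa_0,P\to\infty$, uniformly in $T$ and $Q$.*

*Proof.* On an $\mathrm{SL}(3)$-orbit, the form $dM'/dg$ is a fixed rational multiple of the invariant form on the group. This constant disappears by the product formula. We compare $\int\Psi_v$ with the local factor of $A^*(Q)$.

At infinity, the stabilizer has order $2^u$. So the ratio is $2^{-u}$ times the volume of $\mathrm{SL}(3,\mathbb Z)\backslash\mathrm{SL}(3,\mathbb R)$, up to the part where $\kappa>\kappa_0$.

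Let $p\le P$, and suppose the cubic algebra has $i$ factors. One of them has odd degree. So there are $2^{i-1}$ unramified classes of square norm, and each stabilizer has order $2^{i-1}$. The ratio is $\mathrm{vol}\,\mathrm{SL}(3,\mathbb Z_p)$.

Let $p>P$, and normalize so that the integral points of $\mathcal G$ have measure $1$. Map a triple of vectors in a unimodular $O_p$-lattice to its Gram matrix and determinant. This sends Haar measure to $\mathrm{vol}\,\mathrm{SO}(3,O_p)\,\Psi_p\,dM'/|\mathrm N\mu|_p$. So the ratio is $1+O(p^{-2})$.

Since $\mathrm{SL}(3)$ has Tamagawa number $1$, the lemma follows.

Q.E.D.

**Lemma (4.3)** *If $\Psi_p(M',\mu)\neq0$ and $\mathrm N\mu\ne0$, the invariants of the conic $M'(\tau)$ at the places of $E$ over $p$ have sum zero.*

*Proof.* For $p>P$ the conic is split. Let $p\le P$, let $\delta$ be the class of $M'$, and write $K=\mathbb Q_p[\theta]$. The Brauer class of the conic $M'(x,1)$ over $\mathbb Q_p(x)$ ramifies only at $\theta$, with residue $\delta$. The same is true of $\mathrm{cor}_{K/\mathbb Q_p}(\delta,x-\theta)$. By Faddeev's exact sequence, they differ by a constant class killed by $2$.

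Evaluate at $\tau$ and corestrict from $E_p$. The constant disappears. Since $\delta$ has square norm, what remains is $\mathrm{cor}_{K/\mathbb Q_p}(\delta,h(\theta))$. This vanishes because both classes are unramified.

Q.E.D.

Hence every collection of local forms allowed by the $\Psi_v$ comes from a ternary space $(V,F)$ over $E$ with $\det F=-\gamma$. Only boundedly many $F$ occur. Regard $H=\mathrm{SO}(F)$ as a group over $\mathbb Q$. The map sending $v\in V^3$ to its Gram matrix $M'(\tau)$ and determinant $\mu$ is an $H$-torsor over the part of $\mathcal X$ where $\mathrm N\mu\neq0$. Lebesgue measure on $V^3$ is, up to a rational constant, the product of $dM'/\mathrm N\mu$ and the invariant form on $H$.

Identify $(V\otimes\mathbb R,F/R)$ with the standard space $\mathbb C^3$. We choose a lattice $\mathcal N\subset V$ and functions $\Phi_v\geq0$ on $V^3\otimes\mathbb Q_v$ whose orbital integrals equal $\Psi_v$ on the image of the torsor.

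For $p>P$, take $\mathcal N_p$ unimodular, give its stabilizer volume $1$, and let $\Phi_p$ be the characteristic function of $\mathcal N_p^3$. For $p\le P$, take $\mathcal N_p$ so large that $\mathcal N_p^3$ meets every relevant fiber. This is possible because maximal lattices are conjugate. Let $\Phi_p$ be $\Psi_p$ times the characteristic function of $\mathcal N_p^3$, divided by the orbital integral of the latter. It is bounded, and locally constant where $\mathrm N\mu\ne0$. We make these choices once for each local type. At infinity, multiply $\Psi_\infty$ by a fixed continuous function, properly supported over the base, with integral $1$ on each fiber. Then $\Phi_\infty$ varies in an equicontinuous bounded family with a common compact support.

The product of these local measures on $H$ is $\Upsilon$ times the Tamagawa measure $d\sigma$, where $\Upsilon\asymp|\Delta_E|^{3/2}\asymp R^6$. Put $\Phi=\Upsilon\prod\Phi_v$.

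For $\sigma\in H(\mathbb A)$, let $\mathcal N_\sigma=\sigma_\infty^{-1}(\sigma_f\mathcal N)\subset\mathbb C^3$. On this lattice $F=\widehat M(\tau)$ for a rational pencil $\widehat M$ of size $6$. We have the following.

(4.4) *The entries of $\widehat M$ span a lattice commensurable with $S_1$, with bounded indices, and $\det\widehat M=ch^3$ with $|c|\asymp1$.*

At $p>P$ this is seen by diagonalizing $\mathcal N_p$, and at $p\le P$ there are finitely many types. In particular, $\mathcal N_\sigma$ has covolume $\asymp1$.

**Lemma (4.5)** *Fix a congruence subgroup $\Gamma\subset\mathrm{SL}(6,\mathbb Z)$. Rescale any of the lattices $\mathcal N_\sigma$ to covolume one, and lift it to $\mathrm{SL}(6,\mathbb R)/\Gamma$. As $R\to\infty$, its orbit under $H_\infty=\mathrm{SO}(3,\mathbb C)$ becomes equidistributed.*

*Proof.* The orbit is closed and has finite volume. By Moore's theorem it is ergodic for a unipotent one-parameter subgroup. Dani [8] proved that a unipotent trajectory preserving no proper rational subspace spends all but an $\epsilon$ of its time in a compact set depending only on $\epsilon$. Since $H_\infty$ is irreducible on $\mathbb R^6$, this applies to almost every point of the orbit. So no mass escapes.

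Consider a convergent sequence of the orbit measures. By [12, Theorem 1.1], the limit is the invariant measure on a closed orbit $L\mathbf x$ of a connected group $L$. Moreover, there are $k_i\to1$ such that, for large $i$, the $i$-th orbit contains $k_i\mathbf x$ and $k_i^{-1}H_\infty k_i\subset L$.

As an $H_\infty$-module, $\mathfrak{gl}(6,\mathbb R)$ is the sum of $\mathfrak{gl}(3,\mathbb C)$ and two copies of an absolutely irreducible module of dimension $9$. Each submodule of dimension $9$ in these copies spans, with $\mathfrak{so}(3,\mathbb C)$, the algebra $\mathfrak{so}(3,3)$ of a form $\mathrm{Re}(\xi F)$ with $\xi\in\mathbb C^\times$. This algebra is maximal in $\mathfrak{sl}(6,\mathbb R)$. So if $L$ is proper, it commutes with the complex structures or is such an orthogonal group.

The $i$-th orbit gives the lattice $\mathbf x$ a field $E_i$ of rational endomorphisms and a pencil $\widehat M_i$. In the first case, $E_i$ is the rational commutant of $L$. This contradicts $|\Delta_{E_i}|\to\infty$.

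In the second case, the form defining $L$ lies in all the real planes spanned by the $\widehat M_i$. These planes are rational. They are not all equal, since they determine $E_i$. So they meet in a rational line. By (4.4), the member $\widehat M_i(x_i,y_i)$ on this line, with $x_i,y_i$ coprime integers, is bounded. But it equals $\mathrm{Re}(\xi F)$ with $|\xi|\gg1$, so it has size $\gg R$. This is again a contradiction.

Q.E.D.

Let $\psi$ be a continuous compactly supported function on the space of lattices in $\mathbb C^3$, with $0\le\psi\le1$. Put

$$B(Q)=\sum_F\int_{H(\mathbb Q)\backslash H(\mathbb A)}\psi(\mathcal N_\sigma)\sum_{v\in V^3}\Phi(\sigma^{-1}v)\,d\sigma .$$

Unfolding, and using the theorems of Witt and Hasse–Minkowski, we get

$$(4.6)\qquad B(Q)=\sum_{(M',\mu)\in\mathcal X(\mathbb Q)}\overline\psi(M',\mu)\prod_v\Psi_v(M',\mu).$$

Here $\overline\psi(M',\mu)$ is an average of the values $\psi(\mathcal N_\sigma)$ with $\Phi(\sigma^{-1}v)\neq0$, for a triple $v$ above $(M',\mu)$.

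**Proposition (4.7)** *Let $\varepsilon>0$. If $\psi=1$ on a large enough compact set, then for large $R$ and all $Q\in\mathcal Q$,*

$$|B(Q)-2^{1-u}(1+\vartheta)A(Q)|\le\varepsilon R^6 .$$

*Proof.* Approximate $\Phi_p$, for $p\le P$, from above and below by locally constant functions. The integrand is then $\Upsilon$ times a function on some $\mathrm{SL}(6,\mathbb R)/\Gamma$, taken from a precompact family of compactly supported continuous functions. The adelic orbit maps to a finite union of the orbits in Lemma (4.5). So its average may be replaced by the average over all lattices, with error $o(R^6)$.

By Siegel's mean value formula for triples of vectors [15], the latter average increases to $\int_{V(\mathbb A)^3}\Phi$ as $\psi$ increases to $1$. After division by $\Upsilon$, this is uniform over the family. The sum of these integrals over $F$ is $\prod_v\int\Psi_v$. Since $H$ has Tamagawa number $2$ [15], the assertion follows from (4.1) and Lemma (4.2).

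Q.E.D.

The next lemma identifies the terms which $\psi$ removes.

**Lemma (4.8)** *Suppose $\Phi(\sigma^{-1}v)\neq0$ and $g_{M'}$ is the maximal form of a cubic field. Let $\delta_1,\delta_2$ be the classes of $h(\theta)$ and $M'$. Then $\mathcal N_\sigma$ stays in a compact set if and only if $\kappa(\delta_1\delta_2)$ stays bounded.*

*Proof.* Viewed in $\mathcal N_\sigma$, the triple $v$ is bounded and spans a lattice of covolume $\asymp1$. This lattice has bounded index in its saturation, by (4.4) and because $g_{M'}$ is primitive. So the quotient $\overline{\mathcal N}$ by the saturation has covolume $\asymp1$.

For $e\in\mathcal N_\sigma$, restrict $\widehat M$ to $(v,e)$. Since $\widehat M(\tau)$ has rank $3$, the determinant of this restriction is $h\,h_3$ for a quadratic form $h_3$. This form has bounded denominators, and $|h_3|\ll R^2|e|^2$, where $|e|$ is the length in $\overline{\mathcal N}$.

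Let $\ell$ be the column of products $\widehat M(v,e)$, and write $h(\theta)=\delta_1\alpha^2$. Expanding the determinant at $\theta$ gives

$$h_3(\theta)=\delta_1\delta_2\,\beta(e)^2,\qquad\beta(e)={}^t\ell(\theta)\zeta_2/(\delta_1\alpha).$$

If $\beta(e)=0$, then $\ell\in M'\mathbb Q^3$. So $e$ is congruent, modulo the rational span of $v$, to a vector which is $F$-orthogonal to $v$. Such a vector is zero, because $v$ is an $E$-basis of $V$.

Thus a bounded multiple of $\beta$ embeds $\overline{\mathcal N}$ in $\mathcal L_{\delta_1\delta_2}$, with bounded operator norm. Both lattices have covolume $\asymp1$. So their successive minima are comparable.

Q.E.D.

### §5 The mean square

We can now prove the result announced in the Introduction.

**Theorem (5.1)** *Let $K$ run over the cubic fields of unit rank $u$. Then*

$$\lim_{X\to\infty}\frac{\sum_{|\Delta_K|\le X}|\mathrm{Cl}_K[2]|^2}{\sum_{|\Delta_K|\le X}1}=\begin{cases}15/8&u=2,\\3&u=1.\end{cases}$$

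*Proof.* We first bound the terms of $A(Q)$ and $B(Q)$ which do not come from fields. Let $m(g)$ be the number of $\mathrm{SL}(3,\mathbb Z)$-classes of integral pencils with $g_M=g$. Let $n(g)$ be the index of the ring of $g$ in the maximal order.

**Lemma (5.2)** *Let $g/R^3$ lie in a fixed compact set of separable forms. Suppose that $g$ is integral and maximal at all $p\le P$, but is reducible or not maximal. The sum of $m(g)^2n(g)^{1/5}$ over these $g$ is $\ll XP^{-1/10}+o(X)$. Moreover, $\prod_{p>P}\Psi_p\ll n(g)^{1/5}$. The implied constants do not depend on $P$.*

*Proof.* Fix the cubic algebra $K$ and the odd index $n$. The class of a pencil has even order away from $n$. So there are $\ll n^\epsilon|\mathrm{Cl}_K[2]|$ possible classes. Away from $n$, the integral structure is unique.

At $p\mid n$, pencils correspond to quartic rings with a cubic resolvent ring [2]. A quartic ring of content $c$ has $\ll c^{1+\epsilon}$ resolvents, and is determined by $c$ and an overring of index $c^3$. By Nakagawa [13], the maximal order of a quartic algebra has $\ll n^\epsilon\mathrm{sq}(n)$ suborders of odd index $n$. This is a local statement, so it also applies when the algebra is not a field. Hence the sum of $m(g)$ for given $K,n$ is $\ll n^\epsilon\mathrm{sq}(n)|\mathrm{Cl}_K[2]|$.

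By Proposition (3.4), the irreducible $g$ contribute

$$\ll X\sum_{n>P}\mathrm{sq}(n)^2n^{-9/5+\epsilon}\ll XP^{-1/10}.$$

For reducible $g$, genus theory gives $|\mathrm{Cl}_K[2]|\ll X^\epsilon$. So those with $n>X^{1/10}$ contribute $o(X)$ in the same way. The others also contribute $o(X)$, since there are only $O(X^{3/4+\epsilon})$ reducible forms.

At a place of $E$ over $p>P$, diagonalize $M'(\tau)$, with orders $a_1\le a_2\le a_3$. Lemma (2.1) bounds the local factor by $O((a_2+1)q^{a_1/2})$. The entries of $M'$ lie in a sublattice of $S_1$ of index $\prod q^{a_1}$, so the cube of this index divides $n$. Both partial derivatives of $g$ have order at least $a_2$ at $\tau$. So $a_2\ll\mathrm{ord}_p\mathrm{disc}(g)\ll\mathrm{ord}_pn$ when $p\mid n$. The factor is $1$ when $p\nmid n$. The product is therefore $\ll n^{1/6+\epsilon}$.

Q.E.D.

**Proposition (5.3)** *Let $g$ run over the maximal forms of cubic fields. Let $h$ run over the forms $h_\alpha$, with $\alpha$ primitive in $\mathcal L_{\delta_1}$ and $1\neq\delta_1\in U_K$. Then*

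$$\sum_{g,h}\phi_R(g,h)\bigl(|U_K|-2-2^{1-u}\bigr)=o(X).$$

*Proof.* Let $\Sigma_1=\sum\phi_R(g,h)$. Let $\Sigma_2$ be the same sum taken also over $\delta_2\neq1,\delta_1$. We must show that $\Sigma_2=2^{1-u}\Sigma_1+o(X)$. Let $\varepsilon>0$. We choose $\kappa_0,T,P,\psi$ in this order.

Here $t\ll1$, and each $(g,\delta_1)$ has $\ll\kappa(\delta_1)^{2/3}$ forms $h$, by (1.4). By Proposition (3.4), both sums are $O(X)$, and the terms with some $\kappa(\delta_i)>\kappa_0$ contribute $\ll X\kappa_0^{-1/4}$. Choose $\kappa_0$ so that this is at most $\varepsilon X$.

In the remaining terms, $\alpha^\perp$ has a bounded basis. So $Q$ can be taken with coefficients at most $TR$, where $T$ depends only on $\kappa_0$ and $\phi$. By Proposition (3.2), each $Q$ accounts for $\ll C^{j(Q)}R^6$ of these terms in $\Sigma_2$. It accounts for $\ll R^6$ of them in $\Sigma_1$. By Lemma (2.2), $C^{2j(Q)}$ has bounded mean. By Lemma (2.3)(3), the proportion of $Q$ failing the conditions on $D(Q)$ tends to zero as $P\to\infty$. So, by Cauchy's inequality, the terms with $Q\notin\mathcal Q$ contribute at most $\varepsilon X$ for large $P$.

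Conversely, let $M$ be an integral pencil with block $Q\in\mathcal Q$ and $\phi_R(g_M,h_Q)\neq0$. In an orthonormal basis of the plane, $Q/R$ lies in a compact set of pencils with $D\ne0$. Such pencils have no isotropic vector. So $|e_1|,|e_2|\ll T^{1/2}$. Since $|\alpha|\asymp1$, the lattice of $M$ lies in a compact set. In particular, each class of $M$ arises from $O_T(1)$ pairs $(Q,\mu)$.

Now sum $A(Q)$ and $B(Q)$ over representatives in $\mathcal Q$ of the $\mathrm{GL}(2,\mathbb Z)$-classes. By Lemma (5.2), the forms $g$ which are reducible or not maximal contribute at most $\varepsilon X$ for large $P$ and $R$. The only automorphisms of $Q$ are $\pm1$, so each remaining $(g,h)$ corresponds to exactly two points $(g,\pm\mu)$.

By Lemma (4.8), we can choose $\psi$ so that every triple with all $\kappa(\delta_i)\le\kappa_0$ has its full weight $\phi_R(g,h)$ in (4.6). The other triples have at most this weight. The element $1\in\mathcal L_1$ gives the form $y^2$, so $\kappa(1)\to\infty$ with $R$. Hence, for large $R$, the cases $\delta_1=1$, $\delta_2=1$ and $\delta_1\delta_2=1$ are excluded by $T$, $\chi$ and $\psi$ respectively. Therefore

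$$\sum A(Q)=2\Sigma_1+O(\varepsilon X),\qquad\sum B(Q)=2\Sigma_2+O(\varepsilon X).$$

We may also assume $|\vartheta|\le\varepsilon$. Applying Proposition (4.7) with $\varepsilon/T^6$ gives $\Sigma_2=2^{1-u}\Sigma_1+O(\varepsilon X)$.

Q.E.D.

It remains to remove $h$. Take $\phi(g,h)=r^{-3}\phi_0(g)\phi_1(h/r^2)$, where $\phi_0,\phi_1$ have small supports and $\phi_1\neq0$. For each $(g,\delta_1)$, the sum

$$r^{-3}\sum_h\phi_1(h/r^2R^2)$$

is $\ll\kappa(\delta_1)^{2/3}$, uniformly for $r\geq1$. As $r\to\infty$, it tends to a positive continuous function of $g/R^3$, uniformly for bounded $\kappa(\delta_1)$. This is the usual count of primitive vectors in a lattice of covolume one.

Let $\nu_1,\nu_2$ be the measures which put the masses

$$X^{-1}(|U_K|-1),\qquad X^{-1}(|U_K|-1)(|U_K|-2)$$

at the points $g/R^3$. Propositions (3.4), (5.3) and a partition of unity show that $\nu_2-2^{1-u}\nu_1\to0$ on continuous compactly supported functions of separable forms.

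Every limit of $\nu_1$ is absolutely continuous. Indeed, the classes with $\kappa\le\kappa_0$ are represented by integral pencils with coefficients $O(R)$, and the others have small mass. So we may integrate over the part $t\le t_0$ of a fundamental domain for $\mathrm{GL}(2,\mathbb Z)$ in $\{1/2<|\mathrm{disc}|\le1\}$. Its boundary and the forms with nontrivial stabilizer are null sets. The part $t>t_0$ has mass $O(t_0^{-1/3})$ by Proposition (3.4). Summing over dyadic ranges,

$$\sum_{|\Delta_K|\le X}(|U_K|-1)(|U_K|-2)=2^{1-u}\sum_{|\Delta_K|\le X}(|U_K|-1)+o(X).$$

The number of fields is $\asymp X$, and $|U_K|-1$ has mean $2^{-u}$ by [3]. So $|U_K|^2$ has mean $2^{1-2u}+3\cdot2^{-u}+1$. This proves Theorem (5.1).

Q.E.D.

**Corollary (5.4)** *The cubic fields with even class number have lower density at least $5/24$ among totally real fields, and at least $1/3$ among complex fields.*

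*Proof.* Since $|U_K|$ is a power of two, $(|U_K|-2)(|U_K|-4)/3$ is nonnegative. It equals $1$ when the class number is odd. Its mean is $19/24$ if $u=2$, and $2/3$ if $u=1$.

Q.E.D.

**Remark (5.5)** The use of [12] is qualitative, so the proof gives no rate of convergence in Theorem (5.1). The finiteness of the mean square, and hence the existence of a positive proportion of even class numbers, needs only §§1–3 and [3].
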